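\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Law}{Law}

\title[Log-Sobolev inequality for non-convex gradient fields]{Log-Sobolev inequality and mixing for non-convex gradient fields at low temperature}
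\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ginzburg--Landau interface model; non-convex potential; locally monotone drift; log-Sobolev inequality; Brascamp--Lieb inequality; mixing times}
\subjclass{60K35; 60H10; 60E15; 82C24}

\begin{document}

\begin{abstract}
We prove diffusive relaxation for the Langevin dynamics of non-convex gradient fields at low temperature, on the discrete torus of side $L$ in any dimension $d\ge2$. The log-Sobolev constant and the inverse spectral gap are of exact order $L^2$, and the mixing time is $O(L^2\log L)$. The Brascamp--Lieb inequality holds for all observables, uniformly in $L$. The derivative of the potential is assumed to be Lipschitz and to satisfy the strong monotonicity inequality whenever one of the two arguments is close to the imposed tilt. Vector-valued fields and finite-range interactions without symmetry are allowed. The proof rests on a volume-independent synchronization theorem for locally monotone lattice equations. Potentials that are convex at infinity are covered at every temperature if the tilt is large.
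\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

This paper concerns the speed at which a random interface, or an anharmonic crystal, approaches equilibrium when its interaction is not convex. The standard model is the Ginzburg--Landau dynamics of Funaki and Spohn \cite{FS},
\[
\ud\varphi_t=-\partial\Hcal(\varphi_t)\,\ud t+\sqrt{2/\beta}\,\ud w_t,\qquad
\Hcal(\varphi)=\sum_x W(u+D\varphi(x)),
\]
on a discrete torus of side $L$. Here $D$ is a discrete gradient and $u$ is the tilt. The model is massless. In a single phase one expects it to relax in a time of order $L^2$, like the heat equation.

For uniformly convex $W$, this follows from the Brascamp--Lieb inequality \cite{BL} and the Bakry--\'Emery criterion \cite{BGL}. In dimension one the gradients form a conservative spin system, and diffusive log-Sobolev inequalities are known for non-convex perturbations of convex potentials \cite{LPY,MO}. For $d\ge2$ the gradients satisfy a constraint on every plaquette, and the product structure behind these results is lost.

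For non-convex $W$ and $d\ge2$, most of the literature is about equilibrium. At high temperature, convexity can be restored by integrating out part of the field \cite{CDM,CD}. At intermediate temperature, phases can coexist \cite{BK}. At low temperature, Adams, Buchholz, Koteck\'y and M\"uller \cite{AKM,ABKM} proved local strict convexity of the free energy by a renormalization group analysis. That analysis also gives covariance decay and Gaussian scaling limits \cite{Hi,AK}. Recently, Buchholz, Cotar and Schweiger \cite{BCS} obtained scaling limits and variance inequalities for even monotone scalar potentials at zero tilt and arbitrary temperature. Their class includes the potentials of \cite{BK}, so a uniform Brascamp--Lieb bound for \emph{all} observables cannot hold throughout it, see Remark~\ref{rem:BK}. On the dynamical side, \cite{DNV} derives the hydrodynamic limit from assumptions on the Gibbs measures and the surface tension.

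A bound on the relaxation time has to control arbitrary observables, including those that live on very unlikely fields. For this reason, the renormalization group criterion for log-Sobolev inequalities \cite{BBD} asks for Hessian bounds at all field configurations. As far as we know, it has remained open whether relaxation is diffusive, or even polynomial in $L$, for a fixed non-convex potential at a fixed low temperature in $d\ge2$. We prove that it is diffusive for all potentials whose derivative is Lipschitz and locally monotone in the sense of Hypothesis~\ref{hyp:mon}.

\subsection*{The methods}

Our starting point is the approach of Barrera and T\"olle \cite{BT} to equations with locally monotone drift; for fluids, this type of argument goes back to Mattingly \cite{Ma}. Two solutions are driven by the same noise. Their distance grows at a random rate that depends on only \emph{one} of them, and an exponential martingale controls the time integral of this rate. This gives the $e$-property and a Wasserstein mixing bound when the Hilbert--Schmidt norm of the noise is small.

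The argument needs a strongly dissipative part in the drift. We create one by passing to a preconditioned dynamics with the same invariant measure, compare \cite{HSV}. Its drift contains the Helmholtz projection $\Pi$, a singular integral operator. The Hilbert--Schmidt condition then reads $\beta\gtrsim L^d$. At fixed temperature, however, a positive fraction of the sites lies in the non-convex region, so the exponential estimate has to be made site by site. Since the kernel of $\Pi$ is not uniformly summable, these estimates cannot be combined by a sum over paths.

We combine them by using iterated Lebesgue norms on Wiener space, with one exponent for each unit time interval. As an interval recedes into the past, its exponent decreases from some $q>2$ to $2$. The integrability released in this way pays for the exponential moment of the random rate, over an arbitrarily long time. The norm of $\Pi$ on these spaces is close to one by Meyers' interpolation argument \cite{Me}. Related tools are the expansions in $\Pi$ for convex gradient fields \cite{CS} and the annealed Calder\'on--Zygmund estimates of \cite{DO}. For a massive field theory in infinite volume, a synchronous coupling is used in \cite{DHYZ}.

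Synchronization gives a spectral gap by a classical argument \cite{Ch}. Applied to a perturbed drift, it also gives a transport--information inequality in the spirit of \cite{GLWY}. We turn this into a log-Sobolev inequality by a coupling by change of measure \cite{ATW} and by truncation \cite{BCLS}. The loss from $2$ to $q$ is absorbed by a Sobolev embedding when we return to the original dynamics.

\subsection*{Main contributions}
\begin{enumerate}[(a)]
\item \textbf{A log-Sobolev inequality of optimal order.} Its constant is of order $L^2/\beta$ (Theorem~\ref{thm:main}).
\item \textbf{Brascamp--Lieb without convexity.} The inequality holds for all observables, with four times the constant of the uniformly convex case (Theorem~\ref{thm:main}).
\item \textbf{Mixing times.} The Ginzburg--Landau dynamics mixes in time $O(L^2\log L)$, and the preconditioned dynamics in time $O(\log L)$ (Theorems~\ref{thm:mix} and~\ref{thm:abs}).
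\item \textbf{Smallness of the noise in operator norm.} Theorem~\ref{thm:abs} needs neither reversibility nor non-degeneracy, and its constants do not depend on the volume.
\end{enumerate}
Our class of potentials is not comparable with that of \cite{ABKM}. We need only a Lipschitz derivative, and no closeness to a Gaussian model. On the other hand, we do not treat superquadratic growth, or tilts at which $W(z)-W'(u)\cdot z$ has metastable wells.

\subsection*{Organization of the paper}
Section~\ref{sec:model} states the results. Section~\ref{sec:hyp} contains the hypotheses, the quoted results and the bounds on $\Pi$. Section~\ref{sec:ex} treats the examples. Theorems~\ref{thm:abs}, \ref{thm:main} and~\ref{thm:mix} are proved in Sections~\ref{sec:abs}, \ref{sec:main} and~\ref{sec:mix}, respectively.

\subsection*{Notation}
We write $|\cdot|$ for Euclidean norms and matrix operator norms at a single site. The unnormalized $\ell^2$ and $\ell^p$ norms of fields are $\|\cdot\|$ and $\|\cdot\|_p$. The Wasserstein distances $\Wcal_1,\Wcal_2$ refer to $\|\cdot\|$. Relative entropy is denoted by $\KL$, and $\Ent_\mu(f)=\int f\log f\,\ud\mu-\mu(f)\log\mu(f)$. For a path $w$ and a square integrable function $h$, we put $w^h=w+\int_0^\cdot h_s\,\ud s$. Constants $c,C>0$ may change from line to line. They never depend on $L$, $\beta$, $\sigma$ or $r$.

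\section{The model and main results}\label{sec:model}

Let $d\ge2$, $m\ge1$, $L\ge2$ and $\T=(\Z/L\Z)^d$. Fix a finite set $I\subset\Z^d\setminus\{0\}$ containing the coordinate unit vectors, and put $E=(\R^m)^I$. For $\varphi:\T\to\R^m$ define
\[
D\varphi(x)=(\varphi(x+e)-\varphi(x))_{e\in I}\in E.
\]
Let $\Vcal\subset\ell^2(\T;\R^m)$ be the space of fields with zero sum. Let $H=\ell^2(\T;E)$, let $G=D\Vcal\subset H$, and let $\Pi$ be the orthogonal projection of $H$ onto $G$. The map $D:\Vcal\to G$ is a bijection.

Given $W:E\to\R$, $u\in E$ and $\beta>0$, the Gibbs measure on $\Vcal$ is
\[
\mu(\ud\varphi)=Z^{-1}e^{-\beta\Hcal(\varphi)}\,\ud\varphi,\qquad
\Hcal(\varphi)=\sum_{x\in\T}W(u+D\varphi(x)).
\]
A macroscopic tilt $Q\in\R^{m\times d}$ corresponds to $u=(Qe)_{e\in I}$. We write $\partial$ for the gradient on $\Vcal$. The Ginzburg--Landau dynamics is
\begin{equation}\label{eq:GL}
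\ud\varphi_t=-\partial\Hcal(\varphi_t)\,\ud t+\sqrt{2/\beta}\,\ud w_t,
\end{equation}
with $w$ a standard Brownian motion in $\Vcal$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let Hypotheses~\ref{hyp:lip}, \ref{hyp:mon} and~\ref{hyp:temp} of Section~\ref{sec:hyp} hold. Then for every $L\ge2$ and every Lipschitz function $F:\Vcal\to\R$,
\begin{align}
\Var_\mu(F)&\le\frac4{\beta\lambda}\int\langle\partial F,(D^*D)^{-1}\partial F\rangle\,\ud\mu,\label{eq:BL}\\
\Ent_\mu(F^2)&\le\frac{CL^2}{\beta}\int\|\partial F\|^2\,\ud\mu,\label{eq:LSI}
\end{align}
where $C$ depends only on $d,m,I,\lambda,\Lambda$. The spectral gap of \eqref{eq:GL} lies between $C^{-1}L^{-2}$ and $CL^{-2}$. In particular, the order $L^2/\beta$ in \eqref{eq:LSI} is optimal.
\end{theorem}
\begin{proof}
This is proved in Section~\ref{sec:main}.
\end{proof}

For the solution of \eqref{eq:GL} started at $\varphi\in\Vcal$, define
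\[
\tau^\varphi_{\mathsf{mix}}(\eps)=\inf\Big\{t\ge0:\ \|\Law(\varphi_t)-\mu\|_{\mathrm{TV}}\le\eps\ \text{ and }\ \sqrt\beta\,\Wcal_2(\Law(\varphi_t),\mu)\le\eps\Big\}.
\]

\begin{theorem}\label{thm:mix}
Under the hypotheses of Theorem~\ref{thm:main}, for all $\varphi\in\Vcal$ and $\eps\in(0,1)$,
\[
\tau^\varphi_{\mathsf{mix}}(\eps)\le CL^2\Big[\log\big(L+\sqrt\beta\,\|\varphi\|\big)+\log\frac1\eps\Big],
\]
where $C$ depends only on $d,m,I,\lambda,\Lambda$.
\end{theorem}
\begin{proof}
This is proved in Section~\ref{sec:mix}.
\end{proof}

Both theorems come from a result on the following equation in $G$:
\begin{equation}\label{eq:abs}
\ud X^y_t=A(X^y_t)\,\ud t+B\,\ud w_t,\quad X^y_0=y,\qquad A(y)=-y+\Pi N(y).
\end{equation}
Here $N:E\to E$ acts site by site, $B:H\to G$ is linear, and $w$ is a standard Brownian motion in $H$. Let $(P_t)_{t\ge0}$ be its semigroup.

\begin{theorem}\label{thm:abs}
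Let Hypotheses~\ref{hyp:drift} and~\ref{hyp:noise} hold. There are $\sigma_0,C>0$, depending only on $d,m,I,\theta$, such that if $\sigma\le\sigma_0r$, then
\begin{equation}\label{eq:sync}
\E\|X^y_t-X^0_t\|^2\le Ce^{-(1-\theta)t}\|y\|^2\qquad\text{for all }y\in G,\ t\ge0.
\end{equation}
Moreover, $(P_t)$ has a unique invariant probability measure $\mu_*$. It satisfies $\int\|y\|^2\,\ud\mu_*\le C\sigma^2L^d$ and
\[
\Wcal_2(P_t(y,\cdot),\mu_*)\le Ce^{-(1-\theta)t/2}\big(\|y\|+\sigma L^{d/2}\big).
\]
\end{theorem}
\begin{proof}
This is proved in Section~\ref{sec:abs}.
\end{proof}

We give two classes of examples. The first is the low temperature regime.

\begin{theorem}\label{thm:low}
Let $W\in C^2(E)$ have a bounded Hessian. Suppose that for some $z_0\in E$ and $c_0>0$,
\[
(W'(z)-W'(z_0))\cdot(z-z_0)\ge c_0|z-z_0|^2\qquad\text{for all }z\in E.
\]
Then there are $r,\beta_0>0$ such that Theorems~\ref{thm:main} and~\ref{thm:mix} apply, with uniform constants, whenever $|u-z_0|\le r$ and $\beta\ge\beta_0$.
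\end{theorem}
\begin{proof}
This is proved in Subsection~\ref{sub:low}.
\end{proof}

For the scalar nearest neighbour model $W(z)=\sum_iV(z_i)$, it suffices that $V''$ is continuous and bounded and that $sV'(s)\ge c_0s^2$. The potential need not be even, and the negative part of $V''$ may be arbitrarily large. Examples are $V(s)=s^2/2-b\cos s$ with $1<b<\pi$, and the potentials of \cite{BK}.

The second class includes double-well potentials of quadratic growth.

\begin{theorem}\label{thm:tilt}
Let $W(z)=\sum_{e\in I}V_e(z_e)$. Suppose that each $V_e\in C^2(\R^m)$ has a bounded Hessian that is uniformly positive definite outside a ball. Then for every $\beta>0$, Theorems~\ref{thm:main} and~\ref{thm:mix} apply as soon as $\min_e|u_e|$ is large enough.
\end{theorem}
\begin{proof}
This is proved in Subsection~\ref{sub:tilt}.
\end{proof}

\section{Preliminaries and hypotheses}\label{sec:hyp}

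\subsection{Hypotheses on the potential}

\begin{hypothesis}[Growth]\label{hyp:lip}
$W\in C^1(E)$, and $W'$ is $\Lambda$-Lipschitz.
\end{hypothesis}

\begin{hypothesis}[Local monotonicity]\label{hyp:mon}
There are $\lambda,r>0$ such that
\[
(W'(z)-W'(z'))\cdot(z-z')\ge\lambda|z-z'|^2\qquad\text{whenever }|z-u|\le r,\ z'\in E.
\]
\end{hypothesis}

\begin{hypothesis}[Temperature]\label{hyp:temp}
$\beta r^2\ge K_0$, where $K_0=K_0(d,m,I,\lambda,\Lambda)$ is the constant of Lemma~\ref{lem:red}.
\end{hypothesis}

\subsection{Hypotheses on the drift operator and the noise}

\begin{hypothesis}[Drift]\label{hyp:drift}
$N$ is $2$-Lipschitz and $N(0)=0$. There are $\theta\in[0,1)$ and $r>0$ such that $|N(z)-N(z')|\le\theta|z-z'|$ whenever $|z|\le r$ and $z'\in E$.
\end{hypothesis}

\begin{hypothesis}[Noise]\label{hyp:noise}
$B$ commutes with the translations of $\T$ and has operator norm at most $\sigma$.
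\end{hypothesis}

We identify functions and measures on $\Vcal$ and on $G$ through $D$, and write $\nabla$ for the gradient on $G$. Since $\Pi=D(D^*D)^{-1}D^*$, we have
\begin{equation}\label{eq:grad}
\partial F=D^*\nabla F,\qquad \|\nabla F\|^2=\langle\partial F,(D^*D)^{-1}\partial F\rangle.
\end{equation}

\begin{lemma}[Preconditioning]\label{lem:red}
Assume Hypotheses~\ref{hyp:lip} and~\ref{hyp:mon}. Put $\kappa=\lambda/\Lambda^2$ and
\[
N(z)=z-\kappa\big(W'(u+z)-W'(u)\big),\quad \theta^2=1-\frac{\lambda^2}{\Lambda^2},\quad \sigma^2=\frac{2\kappa}{\beta},\quad B=\sigma\Pi.
\]
Then Hypotheses~\ref{hyp:drift} and~\ref{hyp:noise} hold, and $A=-\frac{\sigma^2}2\nabla(\beta\Hcal)$. The condition $\sigma\le\sigma_0r$ of Theorem~\ref{thm:abs} is Hypothesis~\ref{hyp:temp} with $K_0=2\kappa/\sigma_0^2$.
\end{lemma}
\begin{proof}
The Lipschitz constant of $N$ is at most $1+\lambda/\Lambda\le2$. For $|z|\le r$, expanding the square gives
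\[
|N(z)-N(z')|^2\le(1-2\kappa\lambda+\kappa^2\Lambda^2)|z-z'|^2=\theta^2|z-z'|^2.
\]
The projection $\Pi$ fixes $G$ and annihilates constant fields. Hence $A(y)=-\kappa\Pi W'(u+y)=-\kappa\nabla\Hcal(y)$.
\end{proof}

Hypothesis~\ref{hyp:mon} also gives $W(u+z)\ge W(u)+W'(u)\cdot z+\frac\lambda2|z|^2$. Thus $\mu$ is well defined and has Gaussian tails.

\subsection{Auxiliary results}

We quote five standard results. All Brownian motions in them are finite-dimensional.

\begin{fact}[Exponential martingale inequality, \cite{Us}]\label{f:exp}
Let $F$ be a bounded measurable function of a Brownian path, with $|F(w^h)-F(w)|\le\ell\|h\|_{L^2}$ for all $w$ and $h$. Then $\E e^{\gamma F}\le e^{\gamma\E F+\gamma^2\ell^2/2}$ for all $\gamma\in\R$.
\end{fact}

\begin{fact}[Calder\'on--Zygmund theorem, \cite{BCP,GLY}]\label{f:CZ}
Let $\mathcal X$ be a Banach space. Let $\mathcal K$ be a kernel on $\T$ with values in the bounded operators on $\mathcal X$, and suppose that
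\[
\sup_y\sum_{|x|\ge2|y|}\|\mathcal K(x-y)-\mathcal K(x)\|\le C_0,
\]
where $|x|$ is the graph distance to the origin. If convolution with $\mathcal K$ has norm at most $C_0$ on $\ell^{p_0}(\T;\mathcal X)$ for one $p_0\in(1,\infty)$, then it has norm at most $C(d,p,p_0)C_0$ on $\ell^p(\T;\mathcal X)$ for every $p\in(1,\infty)$.
\end{fact}

The constant does not depend on $L$ because the tori are uniformly doubling.

\begin{fact}[Riesz--Thorin theorem, \cite{BP}]\label{f:RT}
The logarithm of the norm of a linear operator on a complex iterated space $L^{p_1}(L^{p_2}(\cdots L^{p_n}))$, with $1\le p_i<\infty$, is a convex function of $(1/p_1,\dots,1/p_n)$.
\end{fact}

\begin{fact}[Girsanov's theorem]\label{f:gir}
Let $(P_t)$ be the semigroup of $\ud X=A(X)\,\ud t+\sigma\,\ud w$ on $\R^n$, with $A$ Lipschitz and $\sigma>0$. If $\ud Z_s=(A(Z_s)+k_s)\,\ud s+\sigma\,\ud w_s$ with $k$ bounded and progressively measurable, then
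\[
\KL\big(\Law(Z_1)\,\big|\,\Law(Z_0)P_1\big)\le\frac1{2\sigma^2}\,\E\int_0^1\|k_s\|^2\,\ud s.
\]
\end{fact}

\begin{fact}[Reversible diffusions, \cite{BGL,OV}]\label{f:rev}
Let $\nu=e^{-\Psi}\,\ud y$ be a probability measure on $\R^n$ with $\nabla\Psi$ Lipschitz. The semigroup $(P_t)$ of $\ud X=-\frac{\sigma^2}2\nabla\Psi(X)\,\ud t+\sigma\,\ud w$ is symmetric in $L^2(\nu)$, with Dirichlet form $\frac{\sigma^2}2\int\|\nabla F\|^2\,\ud\nu$. Rothaus' inequality holds:
\[
\Ent_\nu(F^2)\le\Ent_\nu\big((F-\nu(F))^2\big)+2\Var_\nu(F).
\]
Suppose that $\Ent_\nu(F^2)\le C_{\mathrm{LS}}\int\|\nabla F\|^2\,\ud\nu$ for all Lipschitz $F$. Then the Poincar\'e constant of $\nu$ is at most $C_{\mathrm{LS}}/2$, and every probability measure $\nu'$ satisfies
\[
\KL(\nu'P_t\,|\,\nu)\le e^{-2\sigma^2t/C_{\mathrm{LS}}}\KL(\nu'\,|\,\nu),\qquad \Wcal_2(\nu',\nu)^2\le C_{\mathrm{LS}}\KL(\nu'\,|\,\nu).
\]
\end{fact}

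\subsection{The Helmholtz projection}

Let $\Omega=\Omega_1\times\dots\times\Omega_K$ be a product of probability spaces. For $\alpha\in(0,1]^K$ put
\[
L_\alpha=L^{1/\alpha_1}\big(\Omega_1;L^{1/\alpha_2}(\Omega_2;\cdots L^{1/\alpha_K}(\Omega_K))\big).
\]
These norms decrease when $\alpha$ increases. H\"older's inequality, applied one variable at a time, gives $\|fg\|_{L_{\alpha+\alpha'}}\le\|f\|_{L_\alpha}\|g\|_{L_{\alpha'}}$. For a random field $v:\Omega\to H$, define
\[
\|v\|_{\ell^pL_\alpha}=\Big(\sum_{x\in\T}\big\||v(x)|\big\|_{L_\alpha}^p\Big)^{1/p}.
\]
The norms $\|v\|_{\ell^pL^2}$ and $\|v\|_{\ell^pL^q}$ are defined in the same way.

\begin{lemma}\label{lem:Pi}
There is $C_2=C_2(d,m,I)\ge1$ with the following property. Let $0<\delta\le\frac14$ and $\frac1q=\frac12-\delta$. Let $p\in[2,q]$ and $\frac12\ge\alpha_1\ge\dots\ge\alpha_K\ge\frac1q$. Then $\Pi$ has norm at most $C_2^{4\delta}$ on $\ell^pL_\alpha$.
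\end{lemma}
\begin{proof}
For $\xi\in[-\pi,\pi]^d$ let $\omega(\xi)=(\exp(i\xi\cdot e)-1)_{e\in I}$, so that $c|\xi|\le|\omega(\xi)|\le C|\xi|$. The operator $\Pi$ is the Fourier multiplier with symbol $|\omega|^{-2}\omega\omega^*\otimes\mathrm{Id}_m$ at nonzero frequencies and $0$ at the origin. The $n$-th derivatives of this symbol are $O(|\xi|^{-n})$.

Split the symbol smoothly into pieces supported where $|\xi|\asymp2^{-j}$, $j\ge0$. Only the pieces with $2^j\le CL$ meet a frequency of $\T$. By integration by parts, the kernel of the $j$-th piece on $\Z^d$ has first differences bounded by
\[
C2^{-j(d+1)}(1+2^{-j}|x|)^{-d-2}.
\]
Since $2^j\le CL$, this bound persists after periodization. Summing over $j$, the kernel of $\Pi$ has first differences bounded by $C(1+|x|)^{-d-1}$. It therefore satisfies the condition of Fact~\ref{f:CZ}, uniformly in $L$.

Complexify $E$, and let $\Omega',\Omega''$ be probability spaces. The projection has norm one on $\ell^2(\T;E)$. Applying Fact~\ref{f:CZ} and Fubini's theorem in turn, we obtain uniform bounds on
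\[
\ell^4(\T;E),\qquad \ell^4(\T;L^4(\Omega'';E)),\qquad \ell^2(\T;L^4(\Omega'';E)),
\]
and then on $\ell^p(\T;L^2(\Omega';L^4(\Omega'';E)))$ for $p=2$ and $p=4$.

Hence the norm of $\Pi$ on $\ell^pL_\alpha$ is at most some $C_2$ when $p\in\{2,4\}$ and $\alpha=(\frac12,\dots,\frac12,\frac14,\dots,\frac14)$, where either group of entries may be empty. Every non-increasing $\alpha\in[\frac14,\frac12]^K$ is a convex combination of such vectors. So Fact~\ref{f:RT} proves the lemma for $\delta=\frac14$.

In general, $(\frac1p,\alpha)=(1-4\delta)(\frac12,\dots,\frac12)+4\delta(\frac1{\tilde p},\tilde\alpha)$, where $(\tilde p,\tilde\alpha)$ is admissible for $\delta=\frac14$. One more application of Fact~\ref{f:RT} completes the proof.
\end{proof}

With $\delta$ and $q$ as above, put
\[
\|v\|_*=L^{d\delta}\|v\|_q.
\]
H\"older's inequality gives $\|v\|\le\|v\|_*$.

\begin{lemma}[Sobolev inequality]\label{lem:sob}
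If $\delta<1/d$, then $\|v\|_*\le CL\|D^*v\|$ for all $v\in G$, with $C=C(d,I,\delta)$.
\end{lemma}
\begin{proof}
Let $\hat v(\xi)=L^{-d}\sum_xv(x)e^{-i\xi\cdot x}$. For $v\in G$ we have $\hat v(0)=0$ and $|\widehat{D^*v}(\xi)|=|\omega(\xi)||\hat v(\xi)|$. Let $q'$ be the conjugate exponent of $q$. By the Hausdorff--Young and H\"older inequalities,
\[
L^{-d/q}\|v\|_q\le\|\hat v\|_{q'}\le\big\||\omega|\hat v\big\|_2\Big(\sum_{\xi\ne0}|\omega(\xi)|^{-1/\delta}\Big)^\delta\le L^{-d/2}\|D^*v\|\cdot CL.
\]
The last step uses $\xi\in(2\pi/L)\Z^d$ and $1/\delta>d$.
\end{proof}

\section{Examples}\label{sec:ex}

In both examples Hypothesis~\ref{hyp:lip} holds with $\Lambda=\sup|W''|$.

\subsection{Low temperature}\label{sub:low}
We prove Theorem~\ref{thm:low}. The assumption implies $W''(z_0)\ge c_0$, so $W''\ge c_0/2$ on a ball of some radius $R$ around $z_0$. Put $\eps=c_0/(6\Lambda)\le1/6$ and $r=\eps R/2$. Let $|u-z_0|\le r$ and $|z-u|\le r$, so that $|z-z_0|\le\eps R$.

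If $|z'-z_0|\le R$, the inequality of Hypothesis~\ref{hyp:mon} holds with constant $c_0/2$. If $t=|z'-z_0|>R$, then $|z-z_0|\le\eps t$, and
\[
(W'(z')-W'(z))\cdot(z'-z)\ge(c_0-3\Lambda\eps)t^2=\frac{c_0}2t^2\ge\frac{c_0}8|z'-z|^2.
\]
Thus Hypothesis~\ref{hyp:mon} holds with $\lambda=c_0/8$. Hypothesis~\ref{hyp:temp} holds for $\beta\ge\beta_0:=K_0/r^2$.

\begin{remark}\label{rem:BK}
Hypothesis~\ref{hyp:temp} cannot be dropped. Let $d=2$, $\beta=1$, $u=0$, and consider the nearest neighbour potentials
\[
V_p(s)=-\log\big(pe^{-\kappa_1s^2/2}+(1-p)e^{-\kappa_2s^2/2}\big).
\]
By the argument above, they satisfy Hypotheses~\ref{hyp:lip} and~\ref{hyp:mon}, locally uniformly in $p\in(0,1)$. The function $\partial_pV_p$ is Lipschitz and $\partial_p^2V_p$ is bounded. Hence \eqref{eq:BL} would bound $\partial_p^2(L^{-2}\log Z)$ uniformly in $L$. This contradicts the first-order transition found in \cite{BK} for $\kappa_1\gg\kappa_2$.
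\end{remark}

\subsection{Large tilt}\label{sub:tilt}
We prove Theorem~\ref{thm:tilt}. Suppose that $V_e''\ge c_0$ outside the ball of radius $R$ around the origin, and put $r=\frac12\min_e|u_e|>R$. If $|z-u|\le r$, then $|z_e|\ge r$ for every $e$. A segment that starts at $z_e$ and meets the ball has length at least $r-R$, of which at most $2R$ lies in the ball. So the average of $V_e''$ over any segment starting at $z_e$ is at least
\[
c_0-\frac{2R(c_0+\Lambda)}{r-R}.
\]
For large $r$, Hypothesis~\ref{hyp:mon} therefore holds with $\lambda=c_0/2$. Since $K_0$ does not depend on $r$, Hypothesis~\ref{hyp:temp} also holds for large $r$.

\section{Proof of Theorem~\ref{thm:abs}}\label{sec:abs}

Assume Hypotheses~\ref{hyp:drift} and~\ref{hyp:noise}. We first fix the parameters. Let
\[
a=\frac{1-\theta}4,\qquad\text{so that}\qquad\theta<1-2a.
\]
Choose $0<\delta<\frac14\wedge\frac1d$ so small that $\vartheta:=C_2^{4\delta}$ satisfies $\vartheta\theta<1-2a$, and put $\frac1q=\frac12-\delta$. A large constant $M$ will be fixed in Lemma~\ref{lem:prop}, and $\sigma_0$ in Lemma~\ref{lem:boot}. All these numbers depend only on $d,m,I,\theta$.

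\subsection{Main estimates}

The drift is Lipschitz and the noise is additive. So \eqref{eq:abs} can be solved for every continuous path $w$, and the solution depends continuously on $w$. Write $X=X^0$ for the solution started at zero, and $X_t(x;w)$ for its value at the site $x$.

We have $\langle A(y),y\rangle\le-(1-\theta)\|y\|^2$ on $G$. The squared Hilbert--Schmidt norm of $B$ is at most $\sigma^2\dim G\le m\sigma^2L^d$. It\^o's formula and the translation invariance of the law of $X$ give
\begin{equation}\label{eq:site}
\E|X_t(x)|^2=L^{-d}\,\E\|X_t\|^2\le\frac{m\sigma^2}{8a}.
\end{equation}

We now define the random rate. It measures how cheaply the noise could be changed so as to push $X_t(x)$ out of the ball of radius $r$. For $h\in L^2(0,\infty;H)$ put
\[
|h|_t^2=\int_0^te^{-2a(t-s)}\|h_s\|^2\,\ud s,\qquad
\rho_t(x;w)=\sup_h\Big\{\Big(1\wedge\frac{|X_t(x;w^h)|}r\Big)-\frac{|h|_t}M\Big\}.
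\]
The supremum may be taken over a countable dense set, so $\rho$ is measurable. It takes values in $[0,1]$, the law of $\rho_t(x)$ does not depend on $x$, and $\rho_0=0$. By the definition,
\begin{equation}\label{eq:rho}
\rho_t(x)=1\ \text{ if }|X_t(x)|\ge r,\qquad |\rho_t(x;w^h)-\rho_t(x;w)|\le\frac{|h|_t}M.
\end{equation}

When working up to a given time, we fix a larger integer $K$. We write the path space on $[0,K]$ as $\Omega_1\times\dots\times\Omega_K$, where $\Omega_k$ carries the increments of $w$ on $[k-1,k]$. No constant will depend on $K$. Define the moving exponents
\[
\alpha_k(t)=\frac1q+\frac{\delta a}2\int_{-\infty}^te^{-a|s-k|}\,\ud s,\qquad k=1,\dots,K.
\]
They lie in $[\frac1q,\frac12]$, increase in $t$, and decrease in $k$. By Lemma~\ref{lem:Pi}, the norm of $\Pi$ on $\ell^pL_{\alpha(t)}$ is at most $\vartheta$ for $p\in\{2,q\}$.

\begin{lemma}[Exponential moments]\label{lem:exp}
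There is $c_1=c_1(a,\delta)>0$ such that if $0\le s<t\le K$ and $\E\rho_t(x)\le\frac12$, then
\[
\|\one_{\{\rho_t(x)=1\}}\|_{L_{\alpha(t)-\alpha(s)}}\le\exp\big(-c_1M^2((t-s)\wedge1)\big).
\]
\end{lemma}
\begin{proof}
Put $\tau=(t-s)\wedge1$ and $\eps_k=\alpha_k(t)-\alpha_k(s)$. Then $\eps_k\ge\frac12\delta a\,\tau e^{-a}e^{-a|t-k|}$. By \eqref{eq:rho}, as a function of the $k$-th block of the noise, $\rho_t(x)$ satisfies the assumption of Fact~\ref{f:exp} with $\ell_k=e^ae^{-a|t-k|}/M$. Therefore
\[
\Sigma:=\sum_k\frac{\ell_k^2}{\eps_k}\le\frac{C(a,\delta)}{M^2\tau}.
\]
Let $\gamma>0$, and let $\E_K$ denote integration over $\Omega_K$. Fact~\ref{f:exp} gives
\[
\|e^{\gamma\rho_t(x)}\|_{L^{1/\eps_K}(\Omega_K)}\le\exp\Big(\gamma\,\E_K\rho_t(x)+\frac{\gamma^2\ell_K^2}{2\eps_K}\Big).
\]
The function $\E_K\rho_t(x)$ has the same Lipschitz constants in the remaining blocks. Repeating the step, we obtain $\|e^{\gamma\rho_t(x)}\|_{L_\eps}\le\exp(\gamma/2+\gamma^2\Sigma/2)$. Now use $\one_{\{\rho=1\}}\le e^{\gamma(\rho-1)}$ and take $\gamma=1/(2\Sigma)$. This bounds the norm of the indicator by $\exp(-1/(8\Sigma))$.
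\end{proof}

Call a jointly measurable family of linear maps $b_s(x;w):E\to E$ \emph{admissible} if
\[
|b_s(x)|\le2,\qquad\text{and}\qquad|b_s(x)|\le\theta\ \text{ unless }\rho_s(x)=1.
\]
We do not require $b$ to be adapted. Let $U(t,s)$ be the propagator of the linear equation $\dot f=-f+\Pi b_tf$ in $H$.

Local monotonicity enters through the following observation. For \emph{any} measurable $H$-valued process $Y$, there is an admissible $b$ with
\begin{equation}\label{eq:b}
N(Y_s)-N(X_s)=b_s(Y_s-X_s).
\end{equation}
Indeed, with $z=X_s(x)$ and $z'=Y_s(x)$, take $b_s(x)=(N(z')-N(z))\otimes(z'-z)/|z'-z|^2$, and $b_s(x)=0$ if $z=z'$. Admissibility follows from Hypothesis~\ref{hyp:drift} and \eqref{eq:rho}.

\begin{lemma}[Propagator]\label{lem:prop}
There are $M$ and $C_1$, depending only on $d,m,I,\theta$, with the following property. Suppose that $\E\rho_s(0)\le\frac12$ for all $s<t$. Then for every admissible $b$, every measurable $v:\Omega\to H$, every $s\le t$ and $p\in\{2,q\}$,
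\[
\|U(t,s)v\|_{\ell^pL^2}\le C_1e^{-2a(t-s)}\|v\|_{\ell^pL^q}.
\]
\end{lemma}
\begin{proof}
Put $\chi(\tau)=\vartheta\big(\theta+2e^{-c_1M^2(\tau\wedge1)}\big)$. As $M\to\infty$,
\[
\Gamma:=\int_0^\infty e^{-(1-2a)\tau}\chi(\tau)\,\ud\tau\longrightarrow\frac{\vartheta\theta}{1-2a}<1.
\]
Fix $M$ such that $\Gamma<1$.

We have $|b_s(x)|\le\theta+2\cdot\one_{\{\rho_s(x)=1\}}$. Apply H\"older's inequality at each site, then Lemmas~\ref{lem:exp} and~\ref{lem:Pi}. For $0\le s'<s''<t$ and any random field $f$, this gives
\begin{equation}\label{eq:step}
\|\Pi b_{s''}f\|_{\ell^pL_{\alpha(s'')}}\le\chi(s''-s')\,\|f\|_{\ell^pL_{\alpha(s')}}.
\end{equation}
The propagator is given by the norm-convergent series
\[
U(t,s)=e^{-(t-s)}\sum_{n\ge0}\int_{s<t_1<\dots<t_n<t}\Pi b_{t_n}\cdots\Pi b_{t_1}\,\ud t_1\cdots\ud t_n.
\]
Put $t_0=s$. Every $L_{\alpha(\cdot)}$ norm lies between the $L^2$ norm and the $L^q$ norm. So $n$ applications of \eqref{eq:step} yield
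\[
\|\Pi b_{t_n}\cdots\Pi b_{t_1}v\|_{\ell^pL^2}\le\|v\|_{\ell^pL^q}\prod_{j=1}^n\chi(t_j-t_{j-1}).
\]
Also $e^{-(t-s)}\le e^{-2a(t-s)}\prod_je^{-(1-2a)(t_j-t_{j-1})}$. Integrating each gap $t_j-t_{j-1}$ over $(0,\infty)$, we bound the $n$-th term by $e^{-2a(t-s)}\Gamma^n\|v\|_{\ell^pL^q}$. The claim follows with $C_1=(1-\Gamma)^{-1}$.
\end{proof}

The propagator estimate in turn implies its own hypothesis.

\begin{lemma}[Bootstrap]\label{lem:boot}
There is $\sigma_0>0$ such that if $\sigma\le\sigma_0r$, then $\E\rho_t(0)\le\frac12$ for all $t\ge0$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Suppose that $\E\rho_s(0)\le\frac12$ for all $s<t$. We show that $\E\rho_t(0)\le\frac14$. Shifts with $|h|_t>M$ do not contribute to the supremum that defines $\rho_t$, so
\begin{equation}\label{eq:boot}
r\rho_t(0)\le|X_t(0)|+\sup_{|h|_t\le M}|X_t(0;w^h)-X_t(0;w)|.
\end{equation}
Let $h=h(w)$ be measurable and finitely valued, with $|h|_t\le M$. Put $f_s=X_s(w^{h(w)})-X_s(w)$. By \eqref{eq:b}, for some admissible $b$,
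\[
\dot f=-f+\Pi bf+Bh,\qquad f_0=0.
\]
Let $\zeta_s=\int_0^se^{-(s-\tau)}Bh_\tau\,\ud\tau$. Since $2(1-a)\ge1$, the Cauchy--Schwarz inequality gives the deterministic bound
\[
\|\zeta_s\|\le\sigma Me^{a(t-s)},\qquad s\le t.
\]
As $\|\cdot\|_q\le\|\cdot\|$, it follows that $\|\Pi b_s\zeta_s\|_{\ell^qL^q}\le2\sigma Me^{a(t-s)}$. Duhamel's formula for $f-\zeta$ reads
\[
f_t=\zeta_t+\int_0^tU(t,s)\Pi b_s\zeta_s\,\ud s.
\]
Hence Lemma~\ref{lem:prop} with $p=q$ gives
\[
\E|f_t(0)|\le\sigma M+2\sigma MC_1\int_0^te^{-a(t-s)}\,\ud s\le\sigma M\Big(1+\frac{2C_1}a\Big).
\]
Choose a dense sequence in the ball $\{|h|_t\le M\}$ of $L^2(0,t;H)$. Let $h(w)$ be the first maximizer of $|X_t(0;w^h)-X_t(0;w)|$ among its first $n$ terms, and let $n\to\infty$. By monotone convergence, the same bound holds for the expectation of the supremum in \eqref{eq:boot}. Together with \eqref{eq:site}, this gives
\[
\E\rho_t(0)\le\frac\sigma r\Big(\sqrt{\frac m{8a}}+M+\frac{2MC_1}a\Big).
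\]
We choose $\sigma_0$ so that the right side is at most $\frac14$ for $\sigma\le\sigma_0r$.

\emph{Step 2.} We show that $\limsup_{t'\downarrow t}\E\rho_{t'}(0)\le\E\rho_t(0)$ for every $t$. Fix $w$, and let $t<t'\le t+1$ and $|h|_{t'}\le M$. Then $\|h\|_{L^2(0,t')}\le Me^{a(t+1)}$. By Gronwall's lemma, $X_{t'}(w^h)-X_t(w^h)\to0$ as $t'\downarrow t$, uniformly over such $h$. Moreover, $|h|_t\le|h|_{t'}+M(e^{a(t'-t)}-1)$. Thus $\limsup_{t'\downarrow t}\rho_{t'}(0;w)\le\rho_t(0;w)$, and Fatou's lemma applies because $0\le\rho\le1$.

\emph{Step 3.} Suppose that $t_*=\inf\{t:\E\rho_t(0)>\frac12\}$ is finite. Step 1 gives $\E\rho_{t_*}(0)\le\frac14$. Step 2 then gives $\E\rho_t(0)\le\frac12$ on an interval to the right of $t_*$, which is a contradiction.
\end{proof}

\subsection{Properties of the semigroup}

From now on $\sigma\le\sigma_0r$, so Lemma~\ref{lem:prop} applies at all times.

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
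By \eqref{eq:b}, $X^y_t-X_t=U(t,0)y$ for some admissible $b$. Lemma~\ref{lem:prop} with $p=2$ gives
\[
(\E\|X^y_t-X_t\|^2)^{1/2}\le C_1e^{-2at}\|y\|,
\]
which is \eqref{eq:sync}. The space $G$ is finite-dimensional. By \eqref{eq:site} and the Krylov--Bogoliubov theorem, there is an invariant measure $\mu_*$ with $\int\|y\|^2\,\ud\mu_*\le m\sigma^2L^d/(8a)$. Compare both $X^y$ and a solution with initial law $\mu_*$ with $X$. The triangle inequality gives the bound on $\Wcal_2$, and this bound implies uniqueness.
\end{proof}

We also need stability under a change of the drift.

\begin{proposition}\label{prop:force}
Let $v:G\to G$ be bounded and Lipschitz. Let $\nu$ be an invariant probability measure of
\begin{equation}\label{eq:Y}
\ud Y_t=(A(Y_t)+v(Y_t))\,\ud t+B\,\ud w_t
\end{equation}
with a finite first moment. Then
\[
\Wcal_1(\nu,\mu_*)\le\frac{C_1}{2a}\Big(\int\|v\|_*^2\,\ud\nu\Big)^{1/2}.
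\]
\end{proposition}
\begin{proof}
Let $Y^y$ start at $y\in G$, and put $v_s=v(Y^y_s)$. By \eqref{eq:b}, for some admissible $b$,
\[
Y^y_t-X_t=U(t,0)y+\int_0^tU(t,s)v_s\,\ud s.
\]
Let $\bar v_s=v_s/\|v_s\|_*$, with $\bar v_s=0$ if $v_s=0$. H\"older's inequality on $\T$ gives
\[
\|\bar v_s\|_{\ell^2L^q}\le L^{d\delta}\|\bar v_s\|_{\ell^qL^q}=(\E\|\bar v_s\|_*^q)^{1/q}\le1.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:prop} with $p=2$,
\[
\E\|U(t,s)v_s\|\le(\E\|v_s\|_*^2)^{1/2}\,\|U(t,s)\bar v_s\|_{\ell^2L^2}\le C_1e^{-2a(t-s)}(\E\|v_s\|_*^2)^{1/2}.
\]
Integrate in $y$ with respect to $\nu$. Jensen's inequality and invariance give
\[
\Wcal_1(\nu,\Law(X_t))\le C_1e^{-2at}\int\|y\|\,\ud\nu+\frac{C_1}{2a}\Big(\int\|v\|_*^2\,\ud\nu\Big)^{1/2}.
\]
Now let $t\to\infty$ and use Theorem~\ref{thm:abs}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We use \eqref{eq:abs} with the choices of Lemma~\ref{lem:red}. Then $\Pi w$ is a standard Brownian motion in $G$. By Fact~\ref{f:rev}, $(P_t)$ is symmetric in $L^2(\mu)$, and so $\mu_*=\mu$.

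\subsection{The Brascamp--Lieb inequality and the spectral gap}

Let $F$ be bounded and Lipschitz with $\mu(F)=0$. By \eqref{eq:sync},
\[
\|P_tF\|_{L^2(\mu)}^2\le\int|P_tF(y)-P_tF(0)|^2\,\mu(\ud y)\le C\operatorname{Lip}(F)^2e^{-4at}\int\|y\|^2\,\ud\mu
\]
for all $t\ge0$. Hence the spectral measure of $F$ for the negative generator is supported in $[2a,\infty)$. Such functions are dense among the centred elements of $L^2(\mu)$, so the spectral gap of $(P_t)$ is at least $2a$. Thus every Lipschitz $F$ satisfies
\begin{equation}\label{eq:PI}
\Var_\mu(F)\le\frac{\sigma^2}{4a}\int\|\nabla F\|^2\,\ud\mu.
\end{equation}
Since $4a=1-\theta\ge\lambda^2/(2\Lambda^2)$, we have $\sigma^2/(4a)\le4/(\beta\lambda)$. In view of \eqref{eq:grad}, this proves \eqref{eq:BL}.

The Dirichlet form of \eqref{eq:GL} is $\beta^{-1}\int\|\partial F\|^2\,\ud\mu$, and $D^*D\ge cL^{-2}$ on $\Vcal$. So its spectral gap is at least $cL^{-2}$.

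For the opposite bound, take a unit vector $\psi\in\Vcal$ proportional to $\cos(2\pi x_1/L)$, so that $\|D\psi\|^2\le CL^{-2}$. Let $F(\varphi)=\langle\varphi,\psi\rangle$. Integration by parts in the direction $\psi$ gives
\[
\int(F-\mu(F))\,\beta\partial_\psi\Hcal\,\ud\mu=1,\qquad
\int(\beta\partial_\psi\Hcal)^2\,\ud\mu=\beta\int\partial_\psi^2\Hcal\,\ud\mu\le\beta\Lambda\|D\psi\|^2.
\]
By the Cauchy--Schwarz inequality, $\Var_\mu(F)\ge cL^2/\beta$, while $\|\partial F\|=1$. So the gap is at most $CL^{-2}$. By Fact~\ref{f:rev}, the log-Sobolev constant is at least $cL^2/\beta$.

\subsection{The log-Sobolev inequality}

Put
\[
J(g)=\sigma^2\int\|\nabla g\|_*^2\,\ud\mu.
\]

\begin{lemma}[Faber--Krahn inequality]\label{lem:FK}
Let $g:G\to[0,\infty)$ be Lipschitz, compactly supported and not identically zero. Then
\[
\mu(g^2)\log\frac1{\mu(g>0)}\le C\big(\mu(g^2)+J(g)\big).
\]
\end{lemma}
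\begin{proof}
First let $g$ instead be smooth, positive and constant outside a compact set, with $\mu(g^2)=1$. Put $\nu=g^2\mu$. We claim that for every Borel set $S$,
\begin{equation}\label{eq:FK}
\nu(S)\ge\tfrac34\quad\Longrightarrow\quad\log\frac1{\mu(S)}\le C(1+J(g)).
\end{equation}
The field $v=\sigma^2\nabla g/g$ is bounded and Lipschitz, and $\int\|v\|_*^2\,\ud\nu=\sigma^2J(g)$. By Fact~\ref{f:rev}, $\nu$ is invariant for \eqref{eq:Y}. Proposition~\ref{prop:force} and Markov's inequality give a coupling $(Y_0,Z_0)$ of $\nu$ and $\mu$ for which the event
\[
\mathcal O=\{\|Z_0-Y_0\|\le R\},\qquad R=\frac{C_1}a\sigma\sqrt{J(g)},
\]
has probability at least $\frac12$.

Take $w$ independent of this coupling, and let $Y$ solve \eqref{eq:Y} from $Y_0$. On $\mathcal O$, put
\[
Z_s=Y_s+(1-s)(Z_0-Y_0),\qquad 0\le s\le1.
\]
Off $\mathcal O$, let $Z$ solve \eqref{eq:abs} from $Z_0$. Then $\ud Z_s=(A(Z_s)+k_s)\,\ud s+B\,\ud w_s$, where
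\[
k_s=\one_{\mathcal O}\big(A(Y_s)-A(Z_s)+v(Y_s)-(Z_0-Y_0)\big)\in G.
\]
Since $A$ is $3$-Lipschitz, $\|k_s\|\le4R+\|v(Y_s)\|$. We have $\|v\|\le\|v\|_*$, and $Y_s$ has law $\nu$. So Fact~\ref{f:gir} yields
\[
\KL(\Law(Z_1)\,|\,\mu)\le CJ(g).
\]
On $\mathcal O$ we have $Z_1=Y_1$. Hence $\P(Z_1\in S)\ge\frac14$ if $\nu(S)\ge\frac34$. The entropy inequality
\[
\P(Z_1\in S)\log\frac1{\mu(S)}\le\KL(\Law(Z_1)\,|\,\mu)+\log2
\]
now proves \eqref{eq:FK}.

Finally, let $g$ be as in the statement, and normalize it so that $\mu(g^2)=1$. Mollify $g$ at scale $1/n$, add the constant $1/n$, and normalize again. The resulting functions $g_n$ are of the kind just considered. They satisfy $g_n\to g$ in $L^2(\mu)$ and $J(g_n)\to J(g)$. Apply \eqref{eq:FK} to $g_n$ and $S=\{g>0\}$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:LSI}]
Let $g\ge0$ be Lipschitz and compactly supported, with $\mu(g^2)=1$. For integers $k\ge0$ put $g_k=(g-2^k)_+\wedge2^k$. Then
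\[
\mu(g_k>0)\le4^{-k},\qquad\sum_kg_k^2\le g^2,\qquad\sum_kJ(g_k)\le J(g).
\]
The last bound holds because $\nabla g_k=\one_{\{2^k<g<2^{k+1}\}}\nabla g$ almost everywhere. Summing Lemma~\ref{lem:FK} over the nonzero $g_k$, we obtain
\[
\sum_kk\,\mu(g_k^2)\le C(1+J(g)).
\]
If $k\ge1$ and $2^{k+1}<g\le2^{k+2}$, then $g_k=2^k$, and so $g^2\log g^2\le Ckg_k^2$. On $\{g\le4\}$ the function $g^2\log g^2$ is bounded. Therefore $\Ent_\mu(g^2)\le C(1+J(g))$.

Apply this to multiples of $|F|$, and remove the support condition by a cutoff, using the Gaussian tails of $\mu$. For all Lipschitz $F$ we get
\[
\Ent_\mu(F^2)\le C\big(\mu(F^2)+J(F)\big).
\]
Rothaus' inequality and \eqref{eq:PI} then give
\[
\Ent_\mu(F^2)\le C\big(\Var_\mu(F)+J(F)\big)\le CJ(F).
\]
By Lemma~\ref{lem:sob} and \eqref{eq:grad}, $\|\nabla F\|_*\le CL\|\partial F\|$. Since $\sigma^2=2\kappa/\beta$, this proves \eqref{eq:LSI} and completes the proof of Theorem~\ref{thm:main}.
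\end{proof}

\section{Mixing times}\label{sec:mix}

Let $(\mathcal P_t)_{t\ge0}$ be the semigroup of \eqref{eq:GL}.

\begin{lemma}[Entropy at time one]\label{lem:ent}
Under the hypotheses of Theorem~\ref{thm:main}, for every $\varphi\in\Vcal$,
\[
\KL(\mathcal P_1(\varphi,\cdot)\,|\,\mu)\le C\big(\beta\|\varphi\|^2+L^{d+2}\big).
\]
\end{lemma}
\begin{proof}
The drift $-\partial\Hcal$ is Lipschitz with constant at most $4|I|\Lambda$. Let $\varphi_s$ solve \eqref{eq:GL} from $\varphi$, and let $\psi\in\Vcal$. The process $Z_s=\varphi_s+(1-s)(\psi-\varphi)$ starts at $\psi$ and ends at $\varphi_1$. It solves \eqref{eq:GL} with an additional drift of norm at most $C\|\varphi-\psi\|$. By Fact~\ref{f:gir},
\[
\KL(\mathcal P_1(\varphi,\cdot)\,|\,\mathcal P_1(\psi,\cdot))\le C\beta\|\varphi-\psi\|^2.
\]
Integrate in $\psi$ with respect to $\mu$, using invariance and the convexity of $\KL$ in its second argument. It remains to note that, by Theorem~\ref{thm:abs},
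\[
\int\|\psi\|^2\,\ud\mu\le CL^2\int\|D\psi\|^2\,\ud\mu\le CL^{d+2}/\beta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mix}}
By \eqref{eq:LSI}, Fact~\ref{f:rev} and Lemma~\ref{lem:ent}, for $t\ge1$,
\[
h(t):=\KL(\mathcal P_t(\varphi,\cdot)\,|\,\mu)\le C\big(\beta\|\varphi\|^2+L^{d+2}\big)e^{-c(t-1)/L^2}.
\]
Pinsker's inequality and Fact~\ref{f:rev} give
\[
\|\mathcal P_t(\varphi,\cdot)-\mu\|_{\mathrm{TV}}^2\le\tfrac12h(t),\qquad
\beta\,\Wcal_2(\mathcal P_t(\varphi,\cdot),\mu)^2\le CL^2h(t).
\]
Both right sides are at most $\eps^2$ once $t\ge CL^2[\log(L+\sqrt\beta\|\varphi\|)+\log(1/\eps)]$, with $C$ large enough. \qed

\begin{remark}
For $W(z)=|z|^2/2$, the lowest Fourier mode is an Ornstein--Uhlenbeck process with rate of order $L^{-2}$. A macroscopic initial profile then needs a time of order $L^2\log L$ to mix. So Theorem~\ref{thm:mix} is sharp within our class. We do not prove a matching logarithmic lower bound for each individual potential.
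\end{remark}

\end{document}
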